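\documentclass[a4paper,12pt]{amsart}

\usepackage{fullpage,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Fb}{\bar{\mathbf{F}}_p}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Prescribed torsion and class numbers of curves]
{Jacobians with prescribed rational torsion and class numbers of
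  curves over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite abelian group $G$ embeds in the group of
rational points of the Jacobian of a curve of genus at most
$(\log |G|)^{2+o(1)}$ over any fixed finite field. It follows that at
least $\exp((\log M)^{1/2-o(1)})$ integers up to $M$ are class numbers
of curves over that field. The curves are normalizations of nodal
plane curves with prescribed tangent lines.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field $\Ff_q$ of characteristic $p$. Let $C/\Ff_q$ be a
smooth projective geometrically connected curve of genus $g$, with
Jacobian $J_C$. The class number of $C$ is
$$
h(C)=|J_C(\Ff_q)|=\prod_{i=1}^{2g}(1-\pi_i),
$$
where the $\pi_i$ are the Frobenius eigenvalues. These have absolute
value $\sqrt{q}$, so
\begin{equation}\label{eq-weil}
h(C)\leq (1+\sqrt{q})^{2g}.
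\end{equation}
The inverse problem asks which integers are class numbers. Its
divisibility form asks how large $g$ must be in order that $h(C)$ be
divisible by a given integer $N$, or that $J_C(\Ff_q)$ contain a given
group.
\par
For arbitrary abelian varieties the answers are known. Howe and
Kedlaya~\cite{hk} proved that every positive integer $N$ is the order
of an abelian variety over $\Ff_2$. The same holds over any $\Ff_q$
for $N$ large~\cite{bclps}, and dimension $O(\log N)$ is enough. For
the group structure, see~\cite{ms}. These results say little about
curves, because the known bounds for the dimension of a Jacobian
covering a given abelian variety are more than exponential
(see~\cite{bl}). Jacobians of prescribed order are studied
in~\cite{bhls}, but there the genus is $2$ and the field varies.
\par
Over a fixed field, the classical constructions of a divisor class of
order $N$, such as that of Friesen~\cite{friesen}, need genus at least
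linear in $N$. The families of Flynn~\cite{flynn} and
Lepr\'evost~\cite{leprevost} reach genus about $\sqrt{N}$ for special
values of $N$. Logarithmic genus is possible for some very special
integers, for instance certain $q^m+1$, by means of supersingular
curves. For general $N$ we know of no earlier bound better than a
power of $N$, whereas~(\ref{eq-weil}) only requires $g\gg\log N$. We
show that a power of $\log N$ always suffices.
\par
The idea is to prescribe the valuations of a family of functions on
the curve. A relation modulo $N$ between powers of a suitable integer
is encoded in a directed graph with $O(\log N)$ vertices. We place the
vertices on a conic, so that the edges become chords, and construct a
plane curve that meets each chord only at its ends, with high contact
at one of them. A product of powers of the equations of the chords
then has a divisor divisible by $N$. The contact conditions are
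overdetermined, and it is the finiteness of the ground field that
makes them compatible.
\par
\medskip
The results are expressed in terms of the following two quantities:
\begin{itemize}
\item $g_q(G)$, for a finite abelian group $G$, is the least genus of
  a curve $C/\Ff_q$ such that $J_C(\Ff_q)$ has a subgroup isomorphic
  to $G$;
\item $\Hc_q(M)$ is the set of integers $h\leq M$ such that $h=h(C)$
  for some curve $C/\Ff_q$.
\end{itemize}

\begin{theorem}\label{th-main}
Let $q$ be a prime power. For every finite abelian group $G$ with
$|G|\geq 3$ we have
\begin{equation}\label{eq-genus}
\log |G|\ll g_q(G)\ll (\log |G|)^2(\log\log |G|)^6,
\end{equation}
and for all large $M$ we have
\begin{equation}\label{eq-count}
|\Hc_q(M)|\geq
\exp\Bigl(c\,\frac{\sqrt{\log M}}{(\log\log M)^3}\Bigr).
\end{equation}
The implied constants and the constant $c>0$ depend only on $q$.
\end{theorem}

This settles the divisibility problem up to the exponent of
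$\log|G|$, which lies between $1$ and $2$. It does not settle the full
inverse problem: we cannot decide whether every large integer is a
class number over $\Ff_q$, or even whether $|\Hc_q(M)|$ exceeds a
fixed power of $M$.
\par
\medskip
\textbf{Credits.} Three ideas are borrowed from earlier work. Passing
to a power in order to remove a gluing obstruction along a reducible
curve over a finite field is the device of Artin's contraction
theorem~\cite{artin}. The use of the Hodge index theorem to show that
a covering stays connected on a curve follows Nori~\cite{nori}.
Lemma~\ref{lm-bertini} is a uniform variant of Poonen's Bertini
theorem~\cite{poonen} and is proved by his method.

\section{Torsion classes from tangent lines}
\label{sec-crit}

We begin with a criterion for a plane curve to carry a divisor class
of given order. In this section the ground field is $\Fb$.
\par
By a \emph{network} we mean a non-empty finite directed graph without
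loops, in which two vertices are joined by at most one edge (counting
both directions), and in which each vertex is of one of two kinds:
\begin{itemize}
\item \emph{active}, with two outgoing edges and at most two incoming
  edges;
\item \emph{terminal}, with no outgoing edge and two incoming edges.
\end{itemize}
Every vertex lies on at least two edges, so a network with $k$ edges
has at most $k$ vertices.
\par
Let $b$ and $N\geq 2$ be integers. A \emph{$(b,N)$-weight} on a
network is an integer-valued function $w$ on the vertices, zero on the
terminal ones, such that $\sum_a w(a)=0$ and
\begin{equation}\label{eq-weight}
b\,w(a)\equiv \sum_{a'\to a}w(a')\mods{N}
\qquad\text{for every vertex } a.
\end{equation}
\par
We use homogeneous coordinates $(x:y:z)$ on $\Pp^2$, and the conic
with equation $\Delta=0$, where $\Delta=yz-x^2$. A \emph{drawing} of a
network is an injective map $a\mapsto \xi_a$ from its vertices to
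$\Fb$. It attaches to a vertex $a$ the point $P_a=(\xi_a:\xi_a^2:1)$
of the conic, and to an edge $a\to a'$ the chord through $P_a$ and
$P_{a'}$. We use the same symbol for this line and for its equation
$$
L_{aa'}=y-(\xi_a+\xi_{a'})x+\xi_a\xi_{a'}z.
$$
Distinct edges give distinct chords, and the chords through $P_a$ are
those of the edges at $a$.
\par
Let $e\geq 1$. A plane curve $Z$ of degree $n=e+4$ is \emph{adapted}
to the drawing if its singular points are exactly the $P_a$, each of
them is an ordinary node, and
\begin{equation}\label{eq-contact}
Z\cdot L_{aa'}=(e+2)P_a+2P_{a'}\qquad\text{for every edge }a\to a'.
\end{equation}

\begin{proposition}\label{pr-crit}
Let $Z$ be a curve of degree $n=e+4$ adapted to a drawing of a network
with $k\leq n/4$ edges. Then $Z$ is irreducible. Let $C$ be its
normalization, let $b=-(e+2)$, let $w$ be a $(b,N)$-weight, and put
$$
f_w=\prod_{a\to a'}L_{aa'}^{w(a)}.
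$$
Then $f_w$ defines a non-zero rational function on $C$, and:
\par
\emph{(1)} The divisor of $f_w$ on $C$ is divisible by $N$.
\par
\emph{(2)} If a prime $\ell$ divides $N$ but does not divide all the
values of $w$, then $f_w$ is not an $\ell$-th power in $\Fb(C)$.
\end{proposition}

\begin{proof}
The curve $Z$ is reduced, as it has finitely many singular points. If
it were a union of curves of degrees $j$ and $n-j$, these would meet
transversally in $j(n-j)\geq n-1$ nodes. There are at most $k<n-1$
nodes, so $Z$ is irreducible. The product $f=f_w$ has degree
$2\sum_a w(a)=0$, so it is a rational function on $\Pp^2$, and its
restriction to $Z$ is defined and non-zero.
\par
By~(\ref{eq-contact}), the chord of an edge ending at $a$ is
transversal to both branches of $Z$ at $P_a$. If $a$ is active, the
chords of the two outgoing edges are the two tangents of the node.
Each of them meets one branch with multiplicity $e+1$ and the other
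with multiplicity $1$.
\par
We now blow up each $P_a$. If $a$ is terminal, the order of $f$ along
the exceptional curve is $\sum_{a'\to a}w(a')\equiv 0\mods{N}$, and
the branches of $Z$ no longer meet the chords above $P_a$.
\par
If $a$ is active, the order of $f$ along the exceptional curve is
$2w(a)+\sum_{a'\to a}w(a')$. Each of the two branches still has
contact of order $e$ with its tangent chord, and we blow up $e$ more
times along each branch. Each centre lies on exactly two components of
the total transform of the chords, namely the latest exceptional curve
and the strict transform of the tangent chord. So the order of $f$
increases by $w(a)$ from each exceptional curve to the next. At the
end the branch meets only the last exceptional curve, along which $f$
has order
$$
(e+2)w(a)+\sum_{a'\to a}w(a')\equiv 0\mods{N}.
$$
\par
Let $S$ be the resulting smooth projective surface. The strict
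transform of $Z$ is smooth, and we identify it with $C$. Since $Z$
meets the chords only at the $P_a$, we have shown that every component
of $\dv_S(f)$ that meets $C$ has multiplicity divisible by $N$. This
proves~(1). There are at most $k$ nodes, and one tangent branch for
each edge, so
\begin{equation}\label{eq-positive}
C^2\geq n^2-4k-ek=n(n-k)>0.
\end{equation}
\par
To prove~(2), assume that $f$ restricts to an $\ell$-th power on $C$.
Near any point of $C$, the function $f$ on $S$ is the product of a
unit and the $\ell$-th power of a rational function. On the other
hand, the order of $f$ along some chord is prime to $\ell$.
\par
Suppose first that $\ell\not=p$. Let $S'$ be the normalization of $S$
in the field $\Fb(S)(f^{1/\ell})$. It is an irreducible projective
surface, and $S'\to S$ has degree $\ell$ and is \'etale over a
neighbourhood of $C$. By our assumption the inverse image of $C$ is a
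disjoint union of $\ell$ copies of $C$. They lie in the smooth locus
of $S'$, and each has self-intersection $C^2>0$. On a resolution of
$S'$ we obtain two disjoint curves of positive self-intersection. This
contradicts the Hodge index theorem, according to which the
intersection form has only one positive direction.
\par
Suppose now that $\ell=p$. The form $\omega=df/f$ on $S$ is regular
near $C$, and its pull-back to $C$ is zero. By the exact sequence
$$
0\to \Oc_C(-C)\to \Omega^1_S|_C\to \Omega^1_C\to 0
$$
and~(\ref{eq-positive}), its image in $H^0(C,\Omega^1_S|_C)$ is zero.
In the affine plane $z=1$ we have $\omega=(A_1\,dx+A_2\,dy)/\Pi$,
where $\Pi$ is the product of the $k$ chords and $A_1$, $A_2$ are
polynomials of degree less than $k$. These polynomials vanish on the
irreducible curve $Z$ of degree $n>k$, so $\omega=0$. This is
impossible, because $\omega$ has a non-zero residue along some chord.
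\end{proof}

\section{Networks of logarithmic size}

To use Proposition~\ref{pr-crit} we need small networks that carry a
weight modulo $N$. Let $b$ and $N\geq 2$ be arbitrary integers.
\par
Put $J=\lfloor\log_2N\rfloor$. There are $2^{J+1}>N$ subsets of
$\{0,\ldots,J\}$, so two of the corresponding sums of powers $b^{4j}$
are congruent modulo $N$. Subtracting them, we find $d$ with
$1\leq d\leq J$ such that $b^{4d}$ is congruent to a combination of
$1,b^4,\ldots,b^{4d-4}$ with coefficients in $\{-1,0,1\}$. With
$m=2d-1$ we write this as
\begin{equation}\label{eq-relation}
b^{2m+2}\equiv\sum_{i=0}^m\eta_i\,b^{2(m-i)}\mods{N},
\qquad \eta_i\in\{-1,0,1\},\quad \eta_0=0.
\end{equation}
\par
We define a network $\Nc(b,N)$. Its active vertices are $u_i^{\eps}$,
$v_i^{\eps}$, $s_i^{\eps}$, for $0\leq i\leq m$ and $\eps=\pm 1$. Its
terminal vertices are $t_i'$ and $t_i''$ for $0\leq i\leq m$, a vertex
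$t_i$ for each $i$ with $\eta_i=0$, and one more vertex $t_*$. The two
edges leaving an active vertex end as follows:
$$
\begin{array}{c|c|c}
\text{vertex}&\text{first edge}&\text{second edge}\\
\hline
u_i^{\eps}&u_{i+1}^{\eps}\quad (t_*\text{ if } i=m)&
v_i^{\eps\eta_i}\quad (t_i\text{ if }\eta_i=0)\\[2pt]
v_i^{\eps}&v_{i-1}^{\eps}\quad (u_0^{\eps}\text{ if } i=0)&
s_i^{\eps}\\[2pt]
s_i^{\eps}&t_i'&t_i''
\end{array}
$$
No two edges have the same ends, because $\eta_0=0$. Each $u_i^{\eps}$
and $s_i^{\eps}$ has one incoming edge, each $v_i^{\eps}$ has at most
two, and each terminal vertex has two.

\begin{lemma}\label{lm-network}
The network $\Nc(b,N)$ has at most $20\log_2N$ vertices, and it
carries a $(b,N)$-weight that takes the value $1$.
\end{lemma}

\begin{proof}
The number of vertices is at most $9(m+1)+1\leq 20d$. Define integers
$\rho_i$ by
$$
\rho_0=b^{m+1},\qquad \rho_{i+1}=b\rho_i-\eta_ib^{m-i}
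\quad (0\leq i\leq m).
$$
For $i\leq m$ we can write $\rho_i=b\rho_i'$ with $\rho_i'\in\Zz$.
By~(\ref{eq-relation}) we have $\rho_{m+1}\equiv 0\mods{N}$. Put
$$
w(u_i^{\eps})=\eps b^{m-i},\qquad w(v_i^{\eps})=\eps\rho_i,\qquad
w(s_i^{\eps})=\eps\rho_i'.
$$
The symmetry in $\eps$ gives $\sum_a w(a)=0$, and also
gives~(\ref{eq-weight}) at the terminal vertices. At $u_i^{\eps}$ and
$s_i^{\eps}$ the two sides of~(\ref{eq-weight}) are equal by
definition. At $v_i^{\eps}$ the congruence is the recurrence for
$\rho_i$, combined with $\rho_{m+1}\equiv 0$ when $i=m$. Finally
$w(u_m^{+1})=1$.
\end{proof}

Next we draw these networks over a small field. A drawing is
\emph{balanced} if, at every vertex $a$ that lies on four edges,
\begin{equation}\label{eq-balanced}
\sum_{a'\to a}\frac{1}{\xi_{a'}-\xi_a}=
\sum_{a\to a'}\frac{1}{\xi_{a'}-\xi_a}.
\end{equation}

\begin{lemma}\label{lm-drawing}
Let $\Nc$ be a disjoint union of networks of the form $\Nc(b,N)$, with
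at most $V$ vertices in all. Let $Q=p^r$ satisfy $Q\geq 2^{13}rV$.
Then $\Nc$ has a balanced drawing with values in $\Ff_Q$ such that:
\par
\emph{(1)} The elements $\xi_a^{p^j}$, for $a$ a vertex and
$0\leq j<r$, are all distinct.
\par
\emph{(2)} No point outside the conic lies on more than $2\log_2Q+1$
chords.
\end{lemma}

\begin{proof}
We place the vertices in at most $V$ steps. First we place all the
$v_i^{\eps}$, one at a time. The only vertices lying on four edges are
the $v=v_i^{\eps}$ with $1\leq i\leq m-1$ and $\eta_i\not=0$. For each
of these we then place $u=u_i^{\eps\eta_i}$ and $s=s_i^{\eps}$
together; the pairs $\{u,s\}$ that arise are disjoint.
Condition~(\ref{eq-balanced}) at $v$ reads
$$
\frac{1}{\xi_s-\xi_v}=\frac{1}{\xi_u-\xi_v}+\kappa,\qquad
\kappa=\frac{1}{\xi_{v_{i+1}^{\eps}}-\xi_v}
-\frac{1}{\xi_{v_{i-1}^{\eps}}-\xi_v}\not=0.
$$
So we choose $\xi_u=\tau$ and set $\xi_s=\mu(\tau)$, where $\mu$ is a
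M\"obius transformation over $\Ff_Q$ whose only fixed point is
$\xi_v$. Last, we place the remaining vertices one at a time. Each
step thus depends on one parameter $\tau\in\Ff_Q$.
\par
We claim that at each step at least $Q/2$ values of $\tau$ preserve
property~(1). It is enough to treat a step that places two vertices.
At most one value has $\mu(\tau)=\infty$. At most $4\sqrt{Q}$ values
put $\tau$ or $\mu(\tau)$ in a proper subfield. At most $2rV$ values
make one of them conjugate to an element already used, and these
include the only solution of $\mu(\tau)=\tau$.
\par
It remains to exclude $\mu(\tau)=\tau^{p^j}$ for $0<j<r$. If
$j\leq r/2$, this equation has at most $p^j+1$ solutions. If $j>r/2$,
it is equivalent to $\mu^{-1}(\tau')=(\tau')^{p^{r-j}}$ for
$\tau'=\mu(\tau)$, and has at most $p^{r-j}+1$ solutions. Altogether
we exclude at most
$$
1+4\sqrt{Q}+2rV+r(\sqrt{Q}+1)\leq Q/2
$$
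values, since $Q\geq 2^{13}rV$ and $r\leq\log_2Q$.
\par
To obtain~(2), consider at each stage the sum
$$
\Psi=\sum_R 2^{\nu(R)},
$$
where $R$ runs over the $Q^2$ points of $\Pp^2(\Ff_Q)$ outside the
conic and $\nu(R)$ is the number of chords through $R$ drawn so far. A
step creates at most $8$ chords. Since $u$ and $s$ are not adjacent,
each new chord joins a fixed point of the conic to a point that
depends injectively on $\tau$. It therefore passes through a given $R$
for at most one $\tau$. Averaging over the admissible $\tau$, we find
one for which $\Psi$ is multiplied by at most
$$
1+\frac{8\cdot 2^8}{Q/2}=1+\frac{2^{12}}{Q}.
$$
If we make such a choice at every step, then at the end
$$
\Psi\leq Q^2\exp(2^{12}V/Q)<2Q^2.
$$
This gives~(2) for the $\Ff_Q$-rational points. Any other point lies
on at most one chord.
\end{proof}

\section{Construction of adapted curves}

In this section we are given a network with $k$ edges and a balanced
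drawing with values in $\Ff_Q$, where $Q=p^r>2$. We assume that
$\Gal(\Ff_Q/\Ff_p)$ permutes the points $P_a$ freely and preserves the
directed edges. We are also given a power $q_1$ of $p$ such that no
point outside the conic lies on more than $q_1$ chords. We put
\begin{equation}\label{eq-e}
e=(Q-1)q_1,\qquad n=e+4,
\end{equation}
and assume that $k\leq n/4$. Let $\Pi$ be the product of the chords, a
form of degree $k$ over $\Ff_p$, and let $B$ be the reduced curve
$\Pi=0$.
\par
We first find a curve with the required behaviour along $B$.

\begin{lemma}\label{lm-glue}
There is a form $F_1\in\Ff_p[x,y,z]$ of degree $n$ such that the curve
$F_1=0$ has an ordinary node at each $P_a$, and
\begin{equation}\label{eq-restrict}
F_1\equiv \Delta^2\,(x-\xi_az)^e\mods{L_{aa'}}
\qquad\text{for every edge } a\to a'.
\end{equation}
\end{lemma}

\begin{proof}
We work over $\Ff_Q$ until the last paragraph. The right-hand sides
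of~(\ref{eq-restrict}) give a section of $\Oc(n)$ on each chord. We
show that these come from a section of $\Oc_B(n)$. This is a local
question at the points $R$ that lie on $j\geq 2$ chords, all of which
are $\Ff_Q$-rational.
\par
We use the following fact: germs on the $j$ chords through $R$ that
all vanish to order at least $j-1$ are the restrictions of a single
germ on the plane. Indeed, the product of the local equations of $j-1$
of the chords is zero on those chords, and vanishes to order exactly
$j-1$ on the remaining one.
\par
Suppose that $R$ is not on the conic. Let $\mathfrak{m}$ be its
maximal ideal, and let $\lambda$ be a linear form over $\Ff_Q$ that
does not vanish at $R$. The only zero of $x-\xi_az$ on $L_{aa'}$ is
$P_a$. So, if $R\in L_{aa'}$, the value of $(x-\xi_az)/\lambda$ at $R$
lies in $\Ff_Q^{\times}$, and~(\ref{eq-e}) gives
$$
\bigl((x-\xi_az)/\lambda\bigr)^e\in 1+\mathfrak{m}^{q_1}.
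$$
All the sections therefore agree with $\Delta^2\lambda^e$ up to terms
of order at least $q_1\geq j$, and they glue at $R$.
\par
Suppose now that $R=P_a$, so that $j\leq 4$. In the chart $z=1$ we use
the coordinates
$$
X=x-\xi_a,\qquad Y=y-\xi_a^2-2\xi_a(x-\xi_a).
$$
Then $\Delta=Y-X^2$, and the chord joining $P_a$ to $P_{a'}$ is
$X=\sigma Y$ with $\sigma=1/(\xi_{a'}-\xi_a)$. The prescribed section
is $O(Y^3)$ on an outgoing chord. It is $Y^2+O(Y^3)$ on an incoming
chord, since $(\xi_a-\xi_{a'})^e=1$. Hence the sections glue at $P_a$
if there is a quadratic form $\Phi_a(X,Y)$ such that
$\Phi_a(\sigma,1)$ equals $0$ for the outgoing chords and $1$ for the
incoming chords. We construct such a form with two non-proportional
linear factors over $\Fb$.
\par
If $a$ is active, let $\sigma_1$, $\sigma_2$ belong to the outgoing
chords, and take
$$
\Phi_a=\gamma(X-\sigma_1Y)(X-\sigma_2Y),\qquad \gamma\not=0.
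$$
If there is at most one incoming chord, a suitable $\gamma$ clearly
exists. If there are two, with parameters $\sigma_3$, $\sigma_4$,
then~(\ref{eq-balanced}) says that
$\sigma_3+\sigma_4=\sigma_1+\sigma_2$. Hence
$$
(\sigma_3-\sigma_1)(\sigma_3-\sigma_2)=
(\sigma_4-\sigma_1)(\sigma_4-\sigma_2)\not=0,
$$
and one value of $\gamma$ suits both.
\par
If $a$ is terminal, with incoming parameters $\sigma_3$, $\sigma_4$,
take
$$
\Phi_a=Y^2+\gamma(X-\sigma_3Y)(X-\sigma_4Y).
$$
Its discriminant is $\gamma^2(\sigma_3-\sigma_4)^2-4\gamma$, which is
non-zero for some $\gamma\in\Ff_Q$. Since the Galois group acts freely
on the vertices, we may choose the forms $\Phi_a$ compatibly with it.
\par
We now have a section of $\Oc_B(n)$. It lifts to a form $F_0$ of
degree $n$, because $H^1(\Pp^2,\Oc(n-k))=0$. At $P_a$ the form $F_0$
has no terms of order less than $2$, and its quadratic part agrees
with $\Phi_a$ on each chord through $P_a$. If there are at least three
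such chords, the quadratic part is $\Phi_a$. If there are two, it
differs from $\Phi_a$ by a multiple of the quadratic part of $\Pi$. We
remove these differences by adding $\Pi A$, where $A$ is a form of
degree $n-k$ with suitable values at the $P_a$. Such a form exists,
since there are at most $k\leq n-k$ points.
\par
Thus the forms over $\Ff_Q$ that satisfy~(\ref{eq-restrict}) and have
quadratic part $\Phi_a$ at each $P_a$ make up a non-empty
Galois-stable affine space. If $F$ belongs to it and $\theta\in\Ff_Q$
has trace $1$ over $\Ff_p$, then the trace of $\theta F$ also belongs
to it. We take this trace for $F_1$.
\end{proof}

It remains to remove the singularities outside $B$. Since $F_1$ and
$\Pi$ vary with $n$, we need a Bertini theorem that is uniform in
them.

\begin{lemma}\label{lm-bertini}
There is an integer $n_0(p)$ with the following property. Let $F_1$
and $\Pi\not=0$ be forms over $\Ff_p$ of degrees $n\geq n_0(p)$ and
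$k\leq n/4$. Then there is a form $A$ over $\Ff_p$ of degree $n-2k$
such that $F=F_1+\Pi^2A$ defines a curve that is smooth outside
$\Pi=0$.
\end{lemma}

\begin{proof}
Put $d=n-2k\geq n/2$, and choose $A$ uniformly at random. Call a
closed point $P$ outside $\Pi=0$ \emph{bad} if $F$ vanishes to order
at least $2$ at $P$. This prescribes the restriction of $A$ to a
subscheme of degree $3\deg P$.
\par
Forms of degree $d$ restrict surjectively to any finite subscheme of
degree at most $d+1$ (\cite[Lemma 2.1]{poonen}). Hence, for $n$ large,
the probability that no rational point is bad is at least
$$
(1-p^{-3})^{p^2+p+1}>\tfrac{1}{3}.
$$
Conditionally on this event, a given point of degree $j$, with
$2\leq j\leq d/4$, is bad with probability $p^{-3j}$. The sum of these
probabilities is at most
$$
\sum_{j\geq 2}\frac{p^{-j}+p^{-2j}}{j}<\tfrac{1}{4}.
$$
So, with probability more than $1/4$, no point of degree at most $d/4$
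is bad.
\par
For the points of larger degree, we work in one of the three standard
affine charts, with coordinates denoted $x$, $y$. Put
$d'=\lfloor (d-1)/p\rfloor$ and $\delta=p^{-d/(4p)}$. We may generate
$A$ as
$$
A=A_0+xA_1^p+yA_2^p+A_3^p,
$$
where $A_0$, $A_1$, $A_2$, $A_3$ are chosen in turn, independently and
uniformly, with $\deg A_0\leq d$ and $\deg A_i\leq d'$ for $i\geq 1$.
The bad points are the common zeros of $\phi=F/\Pi^2$ and its partial
derivatives. With $\phi_0=F_1/\Pi^2+A_0$, these derivatives are
$$
\partial_x\phi=\partial_x\phi_0+A_1^p,\qquad
\partial_y\phi=\partial_y\phi_0+A_2^p.
$$
After multiplication by $\Pi^3$ both become polynomials of degree at
most $2n$.
\par
Let $W$ be an integral closed subscheme of the chart, not contained in
$\Pi=0$, which either has positive dimension or is a point of degree
more than $d/4$. The polynomials of degree at most $j$ span a subspace
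of its coordinate ring, and these subspaces increase strictly with $j$
until they fill the ring. For $j=d'$ the dimension is therefore at
least $\min(d'+1,d/4)\geq d/(4p)$. Since $W$ is reduced, the
probability that $A_i^p$ restricts to a prescribed function on $W$ is
at most $\delta$.
\par
We apply this three times. First, $\partial_x\phi$ is identically zero
with probability at most $\delta$. If it is not, its zero locus
outside $\Pi=0$ has at most $2n$ components, and $\partial_y\phi$
vanishes on one of them with probability at most $2n\delta$. If this
does not happen either, the two derivatives have at most $4n^2$ common
zeros outside $\Pi=0$, by B\'ezout's theorem. These zeros do not
depend on $A_3$, so $\phi$ vanishes at one of degree more than $d/4$
with probability at most $4n^2\delta$.
\par
In all, the probability of a bad point of degree more than $d/4$ is at
most $3(1+2n+4n^2)p^{-n/(8p)}$. This is less than $1/4$ when $n$ is
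large in terms of $p$.
\end{proof}

\begin{corollary}\label{cor-adapted}
Under the assumptions made at the start of this section, if
$n\geq n_0(p)$, there is a plane curve of degree $n$ over $\Ff_p$ that
is adapted to the drawing.
\end{corollary}

\begin{proof}
Take $F=F_1+\Pi^2A$ from Lemmas~\ref{lm-glue} and~\ref{lm-bertini}. It
satisfies~(\ref{eq-restrict}), which gives~(\ref{eq-contact}). In
particular the curve $F=0$ meets $B$ only at the $P_a$. These points
are still ordinary nodes, since $\Pi^2$ vanishes there to order at
least $4$. There is no other singular point.
\end{proof}

\section{Prescribed subgroups and class numbers}

We can now assemble the proof of Theorem~\ref{th-main}.

\begin{proof}[Proof of~\emph{(\ref{eq-genus})}]
The lower bound follows from~(\ref{eq-weil}). For the upper bound it
is enough to construct a curve over $\Ff_p$. We may also assume that
$|G|$ is large, since the groups of bounded order all embed in one
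fixed group.
\par
Write $G=\bigoplus_{j}\Zz/N_j\Zz$ with all $N_j\geq 2$, and put
$V=20\log_2|G|$. Let $r\geq 1$ be the least integer such that $Q=p^r$
satisfies $Q\geq 2^{13}rV$. Let $q_1$ be the least power of $p$ with
$q_1\geq r(2\log_2Q+1)$. Define $e$ and $n$ by~(\ref{eq-e}), and put
$b=-(e+2)$. We have $r\ll\log\log|G|$, $Q\ll r\log|G|$ and
$q_1\ll r^2$, so that
\begin{equation}\label{eq-degree}
Q\leq n\ll (\log|G|)(\log\log|G|)^3.
\end{equation}
\par
By Lemma~\ref{lm-network}, the disjoint union of the networks
$\Nc(b,N_j)$ has at most $V$ vertices. We draw it by means of
Lemma~\ref{lm-drawing}. The $r$ Galois conjugates of this drawing have
disjoint sets of points. Together they form a balanced drawing of the
disjoint union of $r$ copies of the network, on whose vertices the
Galois group acts freely. This larger network has $k\leq 2rV\leq n/4$
edges, and no point outside the conic lies on more than $q_1$ of its
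chords.
\par
By Corollary~\ref{cor-adapted} there is an adapted curve $Z/\Ff_p$ of
degree $n$. It is geometrically irreducible by
Proposition~\ref{pr-crit}. Its normalization $C/\Ff_p$ has genus less
than $n^2/2$, which is within the required bound
by~(\ref{eq-degree}).
\par
Let $w_j$ be equal to the weight of Lemma~\ref{lm-network} on each of
the $r$ copies of $\Nc(b,N_j)$, and to zero elsewhere. This is a
Galois-invariant $(b,N_j)$-weight, so $f_{w_j}$ is defined over
$\Ff_p$. By Proposition~\ref{pr-crit}~(1) we have
$$
\dv_C(f_{w_j})=N_jD_j,
$$
where $D_j$ is a divisor of degree $0$ defined over $\Ff_p$. Sending
the generator of $\Zz/N_j\Zz$ to the class of $D_j$ defines a
homomorphism $G\to J_C(\Ff_p)$.
\par
Suppose that its kernel contains an element of prime order $\ell$.
Then some divisor
$$
D=\sum_{j\,:\,\ell\mid N_j}c_j\,\frac{N_j}{\ell}\,D_j
$$
is principal, where the integers $c_j$ are not all divisible by
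$\ell$. The function $w=\sum c_jw_j$ is a $(b,\ell)$-weight. It is
non-zero modulo $\ell$, because the $w_j$ have disjoint supports and
each takes the value $1$. But $\dv_C(f_w)=\ell D$, so $f_w$ is an
$\ell$-th power in $\Fb(C)$. This contradicts
Proposition~\ref{pr-crit}~(2). Hence $G$ embeds in $J_C(\Ff_p)$.
\end{proof}

\begin{proof}[Proof of~\emph{(\ref{eq-count})}]
Let
$$
T=\exp\Bigl(2c\,\frac{\sqrt{\log M}}{(\log\log M)^3}\Bigr).
$$
By~(\ref{eq-genus}), each prime $\ell$ with $T<\ell\leq 2T$ divides
the class number of a curve over $\Ff_q$ of genus $O(c^2\log M)$, once
$M$ is large. If $c$ is small enough in terms of $q$, this class
number is at most $M$ by~(\ref{eq-weil}). There are $\gg T/\log T$
such primes by Chebyshev's bound, and an integer $h\leq M$ is
divisible by at most $(\log M)/\log T$ of them. Therefore
$|\Hc_q(M)|\gg T/\log M$, and so $|\Hc_q(M)|\geq T^{1/2}$ for large
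$M$.
\end{proof}

\begin{remark}
Take $G$ of prime order $\ell$ in~(\ref{eq-genus}). The lower bound
gives $\log\log\ell\ll\log g$. So over every finite field there are
curves of arbitrarily large genus $g$ whose class number has a prime
factor at least $\exp(c'\sqrt{g}/(\log g)^3)$, where $c'>0$ depends
only on the field.
\end{remark}

\begin{remark}
We have made no attempt to optimize the power of $\log\log|G|$. The
exponent $2$ of $\log|G|$ is a real limit of the argument:
inequality~(\ref{eq-positive}) needs the degree of the plane curve to
exceed the number of chords, and the genus is quadratic in the degree.
A bound $g_q(\Zz/\ell\Zz)\ll\log\ell$ for primes $\ell$ would give
$|\Hc_q(M)|\geq M^{c}$ by the same counting argument. We do not know
whether it holds.
\end{remark}

\begin{thebibliography}{BCLPS}

\bibitem[A]{artin}
M. Artin: \textit{Some numerical criteria for contractability of
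  curves on algebraic surfaces}, Amer. J. Math. 84 (1962), 485--496.

\bibitem[BCLPS]{bclps}
R. van Bommel, E. Costa, W. Li, B. Poonen and A. Smith:
\textit{Abelian varieties of prescribed order over finite fields},
\texttt{arXiv:2106.13651}.

\bibitem[BHLS]{bhls}
R. Br\"oker, E. Howe, K. Lauter and P. Stevenhagen: \textit{Genus-2
  curves and Jacobians with a given number of points}, LMS J. Comput.
Math. 18 (2015), 170--197.

\bibitem[BL]{bl}
J. Bruce and W. Li: \textit{Effective bounds on the dimensions of
  Jacobians covering abelian varieties}, Proc. Amer. Math. Soc. 148
(2020), 535--551.

\bibitem[Fl]{flynn}
E.V. Flynn: \textit{Sequences of rational torsions on abelian
  varieties}, Invent. Math. 106 (1991), 433--442.

\bibitem[Fr]{friesen}
C. Friesen: \textit{Class number divisibility in real quadratic
  function fields}, Canad. Math. Bull. 35 (1992), 361--370.

\bibitem[HK]{hk}
E. Howe and K. Kedlaya: \textit{Every positive integer is the order of
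  an ordinary abelian variety over $\Ff_2$}, Res. Number Theory 7
(2021), Paper No. 59.

\bibitem[L]{leprevost}
F. Lepr\'evost: \textit{Torsion sur des familles de courbes de genre
  $g$}, Manuscripta Math. 75 (1992), 303--326.

\bibitem[MS]{ms}
S. Marseglia and C. Springer: \textit{Every finite abelian group is
  the group of rational points of an ordinary abelian variety over
  $\Ff_2$, $\Ff_3$ and $\Ff_5$}, Proc. Amer. Math. Soc. 151 (2023),
501--510.

\bibitem[N]{nori}
M. Nori: \textit{Zariski's conjecture and related problems}, Ann. Sci.
\'Ecole Norm. Sup. (4) 16 (1983), 305--344.

\bibitem[P]{poonen}
B. Poonen: \textit{Bertini theorems over finite fields}, Ann. of Math.
(2) 160 (2004), 1099--1127.

\end{thebibliography}
\end{document}
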